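\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\NK}{NK}
\DeclareMathOperator{\Cy}{Cy}
\DeclareMathOperator{\diag}{diag}

\newcommand*{\C}{{\mathbb{C}}}
\newcommand*{\Z}{{\mathbb{Z}}}
\newcommand*{\N}{{\mathbb{N}}}
\newcommand*{\Cat}{{\mathcal{C}}}
\newcommand*{\Fac}{{\mathcal{D}}}
\newcommand*{\Hil}{{\mathcal{H}}}
\newcommand*{\Proj}{{\mathcal{P}}}
\newcommand*{\Nil}{{\mathcal{N}}}
\newcommand*{\Kr}{\widetilde{\mathrm{K}}}
\newcommand*{\id}{{\mathrm{id}}}
\newcommand*{\fin}{{\mathrm{f}}}
\newcommand*{\tw}{\langle t\rangle}
\newcommand*{\defeq}{\mathrel{:=}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Polynomial homotopy invariance]{Polynomial homotopy invariance
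  for the algebraic $\K$-theory of $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that $\K_n(A[t])\cong\K_n(A)$ for every
  $C^\ast$-algebra~$A$ and every $n\ge0$.  This settles Rosenberg's
  $\K$-regularity problem for one variable in all non-negative
  degrees.  The result holds also for twisted polynomial rings in any
  number of non-commuting variables.  The proof contracts a cyclic bar
  construction by means of a natural, non-linear section for the
  multiplication.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Algebraic $\K$-theory is not invariant under polynomial homotopies.  The
map $\K_n(R)\to\K_n(R[t])$ fails to be surjective already for $n=1$ and
the Banach algebra $R=\C[\epsilon]/(\epsilon^2)$.  It is bijective if~$R$
is regular Noetherian, and also for $n\ge1$ if~$R$ is regular coherent
(see \cite{Waldhausen:Free, Weibel}).  These criteria miss most
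$C^\ast$-algebras; even $C([0,1])$ is not coherent.  Still, Rosenberg's
work has raised the problem whether all $C^\ast$-algebras are
\emph{$\K$-regular}, that is, whether
$\K_n(A)\cong\K_n(A[t_1,\dots,t_d])$ for all $n$ and~$d$ (see
\cite{Rosenberg:Algebraic, Rosenberg:Comparison}).

The known cases depend on special features of~$A$.  Stable
$C^\ast$-algebras are $\K$-regular as a consequence of Higson's homotopy
invariance theorem \cite{Higson, Rosenberg:Algebraic}.  Corti\~nas and
Phillips have extended this to tensor products with properly infinite
$C^\ast$-algebras~\cite{Cortinas-Phillips}.  The commutative case was
settled by Corti\~nas and Thom~\cite{Cortinas-Thom} using algebraic
geometry, after work of Rosenberg and of Friedlander and
Walker~\cite{Friedlander-Walker}; Aoki has treated real-valued
functions~\cite{Aoki}.  Von Neumann algebras are semihereditary, so that
the criterion for coherent rings applies to them.  None of these methods
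covers, say, the reduced $C^\ast$-algebra of a free group.

In this note, $A$ is an arbitrary real or complex $C^\ast$-algebra and
$\K_n$ always means algebraic $\K$-theory.  We show that
$$
\K_n(A)\cong\K_n(A[t]) \qquad\text{for all $n\ge0$.}
$$
More generally, we may adjoin finitely many non-commuting variables, each
twisted by an automorphism (Theorem~\ref{the:main}).  It follows that
$$
\K_n(A[t,t^{-1}])\cong\K_n(A)\oplus\K_{n-1}(A),
\qquad
\K_n(A[t_1,\dots,t_d])\cong\K_n(A)
$$
for $n\ge0$ and $d\le n+1$.  We do not obtain $\K$-regularity in full.
What remains open is the case of one variable and $n<0$, which would also
remove the bound on~$d$.

Our argument resembles Meyer's computation of the cyclic theories of the
convolution algebra $C^\infty(K)$ of a compact Lie group
in~\cite[Section~6]{Meyer}.  The latter rests on a section for the multiplication
map that commutes with left and right multiplications.  This section makes
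the higher homology of the cyclic bar complex vanish.  A general
$C^\ast$-algebra has no such linear section.  The polar decomposition
provides a non-linear one:
$$
f=b_f\,a_f,
\qquad a_f\defeq|f|^{1/2},
\qquad b_f\defeq f\,|f|^{-1/2}.
$$
It retains a weak form of the bimodule property.  If $vf=gu$, then there is
a canonical operator~$w$ with $vb_f=b_gw$ and $wa_f=a_gu$, so that the two
factorizations $(vb_f)\cdot a_f$ and $b_g\cdot(a_gu)$ differ only by
moving~$w$ across the middle.  This suffices to contract the nilpotent part
of the \emph{non-linear} cyclic bar construction, the cyclic nerve.

The section is not exact and therefore does not act on $\K$-theory
directly.  We get around this by expressing the cokernel of
$\K_n(A)\to\K_n(A[t])$ through cyclic nerves of categories of triangular
matrices.  This step is modeled on the comparison of stable $\K$-theory and
topological Hochschild homology by Dundas and
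McCarthy~\cite{Dundas-McCarthy}.  A second difficulty is that~$w$ acts
between Hilbert modules that are not projective.  To return to projective
modules, we keep track of operators of finite rank.  Compact operators
would not do.  There is a similar effect in~\cite{Meyer}, where only the
smallest of three convolution algebras has the expected periodic cyclic
homology.

For an endomorphism~$x$, the operator $a_xb_x$ is the Aluthge
transform~\cite{Aluthge}.  The fact that it lowers the order of nilpotence
is used by Robert in his study of commutators~\cite{Robert}, and it yields
$\K_1(A[t])\cong\K_1(A)$ at once.  The main work below is to perform this
transform coherently in families.  In low dimensions, the cyclic nerve is
familiar from symbolic dynamics, and Boyle and Schmieding have related its
components to $\K_1(R[t])$ in~\cite{Boyle-Schmieding}.

\section{Preparations}
\label{sec:preparations}

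Let $R$ be a unital ring with automorphisms $\alpha_1,\dots,\alpha_r$.  Let
$R\tw$ be the ring generated by~$R$ and $t_1,\dots,t_r$ with the relations
$xt_k=t_k\alpha_k(x)$ for $x\in R$.  It is the tensor algebra of the
bimodule $\bigoplus t_kR$, which is free of rank~$r$ on both sides.  The
augmentation $t_k\mapsto0$ yields a splitting
$$
\K_n(R\tw)=\K_n(R)\oplus\NK_n(R),
$$
where we suppress the automorphisms from the notation.

Let $\Proj$ be a small model, with a single zero object, for the category
of finitely generated projective right $R$-modules.  Tensoring with
$\bigoplus t_kR$ defines a functor $\Phi\colon\Proj\to\Proj$.  It maps a
matrix~$y$ to $\diag(\alpha_1(y),\dots,\alpha_r(y))$.  For the ordinary
polynomial ring, $\Phi$ is the identity functor, and little is lost by
thinking of this case only.  A map $x\colon P\to\Phi P$ is
\emph{nilpotent} if
$$
x^{(m)}\defeq\Phi^{m-1}(x)\cdots\Phi(x)\,x
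$$
vanishes for some~$m$.  The pairs $(P,x)$ with nilpotent~$x$ form an exact
category~$\Nil_0$.  Let $\Kr_n(\Nil_0)$ be the kernel of the forgetful map
$\K_n(\Nil_0)\to\K_n(\Proj)$.  Waldhausen's theorem on tensor algebras
\cite[\S13]{Waldhausen:Free} asserts that
\begin{equation}  \label{eq:Nil}
  \NK_{n+1}(R)\cong\Kr_n(\Nil_0) \qquad\text{for $n\ge0$.}
\end{equation}
For $R[t]$ this is due to Bass and Quillen (see
\cite[Chapter~V]{Weibel}).

From now on, $A$ is a unital $C^\ast$-algebra with $\ast$-automorphisms
$\alpha_1,\dots,\alpha_r$.  Operators between Hilbert $A$-modules are
understood to be adjointable (see~\cite{Lance}).  We view
$A\subseteq A^2\subseteq\cdots$ as submodules of $\ell^2(A)$.  Let $\Hil$
be the category of all closed submodules of the modules~$A^m$, with
operators as morphisms.  As our model for~$\Proj$ we take the full
subcategory of ranges of projections on the modules~$A^m$.

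Let $\alpha_k$ act on $\ell^2(A)$ coordinatewise and on operators by
conjugation.  Identify $\ell^2(A)^r$ with $\ell^2(A)$ by interleaving the
coordinates.  Then $\Phi E\defeq\bigoplus\alpha_k(E)$ and
$\Phi f\defeq\bigoplus\alpha_k(f)$ define a functor $\Hil\to\Hil$ that
extends the one on~$\Proj$.  It commutes with adjoints and with the
functional calculus of positive operators.

We use three standard facts; see \cite[1.3.8 and 1.4.5]{Pedersen} for the
last two.  First, if $0<\gamma<1$, then the norm limit
$f|f|^{-\gamma}\defeq\lim_{\epsilon\searrow0}f(|f|+\epsilon)^{-\gamma}$
exists.  This operator has absolute value $|f|^{1-\gamma}$, its adjoint has
absolute value $|f^\ast|^{1-\gamma}$, and
$f=(f|f|^{-\gamma})|f|^\gamma$.  Secondly, $0\le h\le k$ implies
$h^\gamma\le k^\gamma$ for $0<\gamma\le1$.  Thirdly, if $x^\ast x\le k$ in
a $C^\ast$-algebra, then $x=yk^{1/4}$ for some~$y$.

An operator has \emph{finite rank} if it factors through some~$A^m$.  Such
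operators form an ideal that is closed under adjoints.  It is also closed
under roots, a property that is studied for general ideals
in~\cite{Gardella-Kitamura-Thiel}.

\begin{lemma}  \label{lem:roots}
  Let $f$ be an operator between Hilbert $A$-modules and let $\gamma>0$.
  Then $f$ has finite rank if and only if $|f|^\gamma$ has finite rank.
\end{lemma}

\begin{proof}
  Since $|f|^2=f^\ast f$ and $f=(f|f|^{-1/2})|f|^{1/2}$, it suffices to
  show that $h^\gamma$ has finite rank whenever $h\ge0$ has finite rank
  and $0<\gamma\le1$.  Write $h=cd$, where~$d$ takes values in~$A^m$.  Then
  $h^2\le\|c\|^2|d|^2$ and hence
  $h^{2\gamma}\le\|c\|^{2\gamma}|d|^{2\gamma}$.  It follows that
  $h^\gamma=y|d|^{\gamma/2}$ for some~$y$.  Finally,
  $|d|^{\gamma/2}=g^\ast g$ for the operator $g\defeq d|d|^{\gamma/4-1}$,
  which takes values in~$A^m$.
\end{proof}

\section{A natural section for the multiplication}
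\label{sec:section}

Let $f\colon E\to G$ be a morphism in~$\Hil$.  The closure of
$|f|^\gamma E$ does not depend on $\gamma>0$.  We denote it by $I(f)$.  It
is again an object of~$\Hil$.  From now on we regard the two factors of~$f$
as operators
$$
a_f\defeq|f|^{1/2}\colon E\to I(f),
\qquad
b_f\defeq f|f|^{-1/2}\colon I(f)\to G.
$$
They are adjointable because $|f|^{1/2}$ and
$(f|f|^{-1/2})^\ast=|f|^{1/4}(f|f|^{-3/4})^\ast$ take values in~$I(f)$.  We
have
$$
b_fa_f=f, \qquad a_f^\ast a_f=|f|, \qquad b_fb_f^\ast=|f^\ast|,
\qquad b_f^\ast f=|f|^{3/2}.
$$
In particular, $a_f$ and~$b_f^\ast$ have dense range, and~$b_f$ is
injective.  By Lemma~\ref{lem:roots}, $a_f$ and~$b_f$ have finite rank
if~$f$ has.

A \emph{square} $(u,v)\colon f\to g$ is a pair of morphisms with $vf=gu$.
The squares are the morphisms of the arrow category.  The next lemma is a
version of the Heinz interpolation inequality for Hilbert modules.

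\begin{lemma}  \label{lem:natural}
  For each square $(u,v)\colon f\to g$ in~$\Hil$, there is a unique operator
  $I(u,v)\colon I(f)\to I(g)$ with
  $$
  I(u,v)\,a_f=a_g\,u, \qquad b_g\,I(u,v)=v\,b_f.
  $$
  This makes~$I$ a functor on the arrow category, and $I\Phi=\Phi I$.
\end{lemma}

\begin{proof}
  Let $C\defeq\|u\|\,\|v\|$.  We estimate
  $$
  (u^\ast|g|u)^2
  \le\|u\|^2\,u^\ast g^\ast gu
  =\|u\|^2\,f^\ast v^\ast vf
  \le C^2|f|^2.
  $$
  Taking square roots, we get $u^\ast|g|u\le C|f|$.  Thus
  $\|a_gu\xi\|^2\le C\|a_f\xi\|^2$, and $a_f\xi\mapsto a_gu\xi$ extends to
  a bounded map $w\colon I(f)\to I(g)$.  The same estimate for the square
  $(v^\ast,u^\ast)\colon g^\ast\to f^\ast$ reads
  $v|f^\ast|v^\ast\le C|g^\ast|$.  Hence
  $b_g^\ast\eta\mapsto b_f^\ast v^\ast\eta$ extends to a bounded map
  $w'\colon I(g)\to I(f)$.  Since
  $$
  \langle wa_f\xi,b_g^\ast\eta\rangle
  =\langle gu\xi,\eta\rangle
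  =\langle vf\xi,\eta\rangle
  =\langle a_f\xi,w'b_g^\ast\eta\rangle,
  $$
  the map~$w$ has the adjoint~$w'$.  Both equations now hold for
  $I(u,v)\defeq w$.  The first one determines~$w$ because~$a_f$ has dense
  range.  The remaining assertions follow from this uniqueness and
  $|\Phi f|=\Phi|f|$.
\end{proof}

We also need filtered modules.  Let $\Hil_p$ be the category whose objects
are the $p$-tuples of objects of~$\Hil$ and whose morphisms are the upper
triangular matrices of operators.  Let $\Proj_p\subseteq\Hil_p$ be the full
subcategory of tuples from~$\Proj$.  The functor~$\Phi$ acts entrywise, and
a matrix has finite rank if all its entries have.  We identify $\Hil_{p-1}$
with the subcategory of tuples whose last component is zero.  The
category~$\Hil_0$ consists of the zero object.

We split off the last component, writing objects as $E=(E',E'')$ with
$E'\in\Hil_{p-1}$ and $E''\in\Hil$, and morphisms as
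$f=\bigl(\begin{smallmatrix}f'&f^\sharp\\0&f''\end{smallmatrix}\bigr)$.
For $f\colon E\to G$ and a square $(u,v)\colon f\to g$ in~$\Hil_p$, let
$$
J(f)\defeq\bigl(G',I(f'')\bigr),
\qquad
J(u,v)\defeq
\begin{pmatrix}v'&v^\sharp\,b_{f''}\\0&I(u'',v'')\end{pmatrix}.
$$

\begin{lemma}  \label{lem:J}
  These formulas define a functor~$J$ from the arrow category of~$\Hil_p$
  to~$\Hil_p$ that commutes with~$\Phi$.  It has the following properties:
  \begin{enumerate}
  \item $J(\id_E)=E$, and $J(u,u)=u$ for squares between identity morphisms;
  \item if $f$ and~$g$ are composable and of finite rank, then the square
    $(f,g)\colon f\to g$ is mapped to a morphism of finite rank.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Consider squares $(u_1,v_1)\colon f\to g$ and $(u_2,v_2)\colon g\to h$.
  By Lemma~\ref{lem:natural}, the upper right entry of
  $J(u_2,v_2)J(u_1,v_1)$ is
  $$
  v_2'v_1^\sharp b_{f''}+v_2^\sharp b_{g''}I(u_1'',v_1'')
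  =(v_2'v_1^\sharp+v_2^\sharp v_1'')\,b_{f''}
  =(v_2v_1)^\sharp\,b_{f''}.
  $$
  Hence~$J$ is a functor.  It commutes with~$\Phi$ because~$I$ does.
  Property~(1) follows from $a_\id=b_\id=\id$.  For~(2), uniqueness in
  Lemma~\ref{lem:natural} yields $I(f'',g'')=a_{g''}b_{f''}$.  So each
  entry of $J(f,g)$ has a factor of finite rank.
\end{proof}

\section{Reduction to cyclic nerves}
\label{sec:reduction}

Let $\Cat$ be a small additive category with an additive
endofunctor~$\Phi$.  A \emph{$q$-cycle} in~$\Cat$ is a diagram
$$
E_0\to E_1\to\cdots\to E_q\to\Phi E_0.
$$
We call $E_q\to\Phi E_0$ its \emph{last arrow}.  Applying the powers
of~$\Phi$, we continue the cycle to an infinite sequence with
$E_{j+q+1}=\Phi E_j$.  The cycle is \emph{nilpotent} if all sufficiently
long composites in this sequence vanish.  The nilpotent cycles form a
simplicial set $\Cy(\Cat)$, the \emph{nilpotent cyclic nerve}.  The
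face~$d_i$ omits the objects~$E_j$ with $j\equiv i\bmod(q+1)$, and the
degeneracy~$s_i$ repeats them with identity arrows.

In the rest of this section, $\Proj$ belongs to an arbitrary ring~$R$ as in
Section~\ref{sec:preparations}.  The nilpotent $q$-cycles in~$\Proj$ form
an exact category~$\Nil_q$, in which exactness is tested on the underlying
modules.  These categories form a simplicial exact category.  Forgetting
the arrows defines a simplicial exact functor
$U\colon\Nil_q\to\Proj^{q+1}$.  For each~$q$, it has a section that inserts
zero arrows.  Let $\Kr_n(\Nil_q)$ be the kernel of $\K_n(U)$.

The following argument is due to Davis, Khan and Ranicki for cycles with
two arrows~\cite{Davis-Khan-Ranicki}.

\begin{lemma}  \label{lem:constant}
  All simplicial operators induce isomorphisms between the groups
  $\Kr_n(\Nil_q)$.  The two faces $\Nil_1\to\Nil_0$ induce the same
  isomorphism.
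\end{lemma}

\begin{proof}
  It suffices to show that $s_{q-1}\colon\Nil_{q-1}\to\Nil_q$ induces an
  isomorphism for each $q\ge1$.  Indeed, then so do the iterated
  degeneracies $\Nil_0\to\Nil_q$, and these are compatible with all
  simplicial operators.  We have $d_qs_{q-1}=\id$, so that we only have to
  consider $s_{q-1}d_q$.

  Let~$X$ be a nilpotent $q$-cycle that ends with
  $f\colon P_{q-1}\to P_q$ and $g\colon P_q\to\Phi P_0$.  Replace this end
  by
  $$
  P_{q-1}\xrightarrow{\binom10}P_{q-1}\oplus P_q
  \xrightarrow{(gf,\;g)}\Phi P_0
  $$
  to get another nilpotent cycle~$X^+$.  Let $T(P)$ be the cycle with~$P$ in
  position~$q$ and zero elsewhere.  The inclusion of~$P_{q-1}$ and the
  surjection $(f,1)\colon P_{q-1}\oplus P_q\to P_q$ yield exact sequences
  $$
  s_{q-1}d_qX\rightarrowtail X^+\twoheadrightarrow T(P_q),
  \qquad
  T(P_{q-1})\rightarrowtail X^+\twoheadrightarrow X
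  $$
  of exact functors of~$X$.  The functors $T(P_q)$ and $T(P_{q-1})$ factor
  through~$U$.  By the additivity theorem, $s_{q-1}d_q$ acts as the identity
  on $\Kr_n(\Nil_q)$.
\end{proof}

\begin{proposition}  \label{pro:criterion}
  If $\Cy(\Proj_p)$ is weakly contractible for all~$p$, then $\NK_n(R)=0$
  for all $n\ge1$.
\end{proposition}

\begin{proof}
  Let $S_\bullet$ be Waldhausen's construction and let $s_\bullet$ be its
  simplicial set of objects.  For an exact category~$\mathcal{E}$, the
  space $|s_\bullet\mathcal{E}|$ is connected and
  $\pi_{n+1}|s_\bullet\mathcal{E}|=\K_n(\mathcal{E})$ (see
  \cite[\S\S1.3, 1.4, 1.9]{Waldhausen:Spaces}).  A filtered cycle is the same
  as a cycle of filtered modules, so that
  $$
  s_p\Nil_\bullet=\Cy(S_p\Proj).
  $$

  Let~$\Cat$ be the category of objects of $S_p\Proj$ together with a
  splitting of the filtration, with the morphisms of $S_p\Proj$.  We get
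  functors $S_p\Proj\leftarrow\Cat\to\Proj_p$ by forgetting the splitting
  and by writing morphisms as matrices between the successive quotients.
  Both commute with~$\Phi$, are fully faithful, and are surjective on
  objects.  Such a functor induces a trivial fibration on~$\Cy$ because a
  cycle lifts uniquely once its objects have been lifted.  Hence
  $s_p\Nil_\bullet$ is weakly contractible for each~$p$, and so is the
  bisimplicial set $s_\bullet\Nil_\bullet$.

  Now we realize in the other order.  Consider the homotopy fiber sequences
  $$
  F_q\to|s_\bullet\Nil_q|\xrightarrow{U}|s_\bullet\Proj|^{q+1}.
  $$
  Their bases are connected, so that realization in~$q$ yields a homotopy
  fiber sequence \cite[Lemma~5.2]{Waldhausen:Free}.  Its total space is
  contractible by the previous paragraph.  Its base is contractible because
  the faces and degeneracies merely omit and repeat factors.  Thus
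  $|F_\bullet|$ is weakly contractible.  Since~$U$ has a section for
  each~$q$, the space~$F_q$ is connected with
  $\pi_{n+1}F_q=\Kr_n(\Nil_q)$.  By Lemma~\ref{lem:constant}, all structure
  maps of~$F_\bullet$ are weak equivalences, and so is
  $F_0\to|F_\bullet|$.  Therefore, $\Kr_n(\Nil_0)=0$ for $n\ge0$, and we
  conclude by~\eqref{eq:Nil}.
\end{proof}

\section{Passage to Hilbert modules}
\label{sec:Morita}

We return to the $C^\ast$-algebra~$A$.  The nilpotent cycles whose last
arrow has finite rank form a simplicial subset
$\Cy^\fin(\Hil_p)\subseteq\Cy(\Hil_p)$, which contains $\Cy(\Proj_p)$.  We
are going to show that this enlargement does not change the homotopy type.

\begin{lemma}  \label{lem:flat}
  Let $c\colon P\to G$ be a morphism in~$\Hil_p$ with $P\in\Proj_p$.  Then
  $c=\bar cw$ for morphisms $w\colon P\to\bar P$ and
  $\bar c\colon\bar P\to G$ with $\bar P\in\Proj_p$ and $\ker w=\ker c$.
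\end{lemma}

\begin{proof}
  Let $Q\in\Proj$ be the direct sum of the components~$P_j$ of~$P$, and let
  $c_i\colon Q\to G_i$ be the $i$th row of~$c$.  Put
  $\bar P\defeq(Q,\dots,Q)$.  Let~$w$ have the rows $|c_i|^{1/2}$ and let
  $\bar c\defeq\diag(c_i|c_i|^{-1/2})$.  The operators $c_i$ and
  $|c_i|^{1/2}$ have the same kernel.  It contains~$P_j$ for $j<i$, so
  that~$w$ is upper triangular.
\end{proof}

For a morphism $g\colon E\to\Phi G$ in~$\Hil_p$, let $\Fac(g)$ be the
category of triples $(P,a,c)$ with
$$
P\in\Proj_p,\qquad a\colon E\to\Phi P,\qquad c\colon P\to G,
\qquad \Phi(c)\,a=g.
$$
A morphism $(P_1,a_1,c_1)\to(P_2,a_2,c_2)$ is a map $w\colon P_1\to P_2$
with $\Phi(w)a_1=a_2$ and $c_2w=c_1$.

\begin{lemma}  \label{lem:filtered}
  If~$g$ has finite rank, then $\Fac(g)$ is filtered.  Hence its nerve is
  contractible.
\end{lemma}

\begin{proof}
  The $i$th row of~$g$ is an operator from $\bigoplus_{j\ge i}E_j$ to
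  $\bigoplus_k\alpha_k(G_i)$.  Its $k$th component has finite rank and can
  be written as $\alpha_k(y_{ik})z_{ik}$ with $y_{ik}\colon A^m\to G_i$.
  Let $P_i\defeq(A^m)^r$ and $c_i\defeq(y_{i1},\dots,y_{ir})$.  Let the
  $i$th row of~$a$ consist of the maps~$z_{ik}$ into the $k$th summand of
  $\alpha_k(P_i)$.  Then $(P,a,\diag(c_i))$ is an object of $\Fac(g)$.

  Given two objects $(P^\nu,a^\nu,c^\nu)$, $\nu=1,2$, apply
  Lemma~\ref{lem:flat} to the map
  $c\defeq(c^1,c^2)\colon P^1\oplus P^2\to G$.  Let~$\iota^\nu$ be the
  inclusions of the summands.  The difference
  $\Phi(\iota^1)a^1-\Phi(\iota^2)a^2$ is annihilated by~$\Phi(c)$ and hence
  by~$\Phi(w)$.  So the maps $w\iota^\nu$ are morphisms to the common object
  $(\bar P,\Phi(w\iota^1)a^1,\bar c)$.

  Finally, if $u$ and~$v$ are parallel morphisms to $(P,a,c)$, then
  $c(u-v)=0$.  Lemma~\ref{lem:flat} yields a morphism
  $w\colon(P,a,c)\to(\bar P,\Phi(w)a,\bar c)$ with $wu=wv$.
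\end{proof}

\begin{proposition}  \label{pro:Morita}
  The inclusion $\Cy(\Proj_p)\to\Cy^\fin(\Hil_p)$ is a weak equivalence.
\end{proposition}

\begin{proof}
  We adapt the bisimplicial proof of Morita invariance due to Dennis and
  Waldhausen (see~\cite{Waldhausen:Topological}).  Let $W_{k,l}$ be the set
  of nilpotent cycles
  $$
  P_0\to\cdots\to P_k\to E_0\to\cdots\to E_l\to\Phi P_0
  $$
  with $P_i\in\Proj_p$ and $E_j\in\Hil_p$.  Let $W^0\subseteq W$ be the
  bisimplicial subset where the objects~$E_j$ lie in~$\Proj_p$ as well.
  Omitting all~$E_j$ or all~$P_i$, respectively, we get a commuting diagram
  $$
  \begin{array}{ccccc}
    \Cy(\Proj_p)&\longleftarrow&W^0&\longrightarrow&\Cy(\Proj_p)\\[2pt]
    \big\|&&\big\downarrow&&\big\downarrow\\[2pt]
    \Cy(\Proj_p)&\longleftarrow&W&\longrightarrow&\Cy^\fin(\Hil_p).
  \end{array}
  $$
  For the maps to the left, fix~$k$.  The fiber over a $k$-cycle is the
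  nerve of the category of factorizations of its last arrow through objects
  of $\Proj_p$ or~$\Hil_p$.  This category has an initial object.  For the
  maps to the right, fix~$l$.  The fiber over an $l$-cycle with last
  arrow~$g$ is the nerve of $\Fac(g)$, which is contractible by
  Lemma~\ref{lem:filtered}.  Thus all four horizontal maps realize to weak
  equivalences.  The same follows for the middle vertical map and then for
  the right one.
\end{proof}

\section{Contraction of the cyclic nerve}
\label{sec:contraction}

Our homotopies are not simplicial.  We therefore describe the points of the
geometric realization by step functions, following
Drinfeld~\cite{Drinfeld}.

A \emph{path} is a functor~$X$ from the ordered set $[0,\infty)$
to~$\Hil_p$ with the following three properties; we denote its arrows by
$X(\theta,\theta')\colon X(\theta)\to X(\theta')$.
\begin{itemize}
\item There is a partition of $[0,1)$ into finitely many intervals
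  $[\tau_j,\tau_{j+1})$ on each of which~$X$ is constant, with identity
  arrows.
\item $X(\theta+1)=\Phi X(\theta)$ and
  $X(\theta+1,\theta'+1)=\Phi X(\theta,\theta')$.
\item There is $\ell>0$ with $X(\theta,\theta+\ell)=0$ for all~$\theta$.
\end{itemize}
Use the coordinates $0=\tau_0\le\tau_1\le\dots\le\tau_{q+1}=1$ on the
simplex~$\Delta^q$, and put $\tau_{j+q+1}\defeq\tau_j+1$.  A nilpotent
$q$-cycle $(E_j)$ and a point $\tau\in\Delta^q$ determine the path with
value~$E_j$ on $[\tau_j,\tau_{j+1})$.  Faces correspond to empty intervals
and degeneracies to superfluous subdivision points.  Each path has a unique
coarsest partition and hence comes from a unique interior point of a
non-degenerate simplex.  Thus we may identify $|\Cy(\Hil_p)|$ with the set
of paths.  A path lies in $|\Cy^\fin(\Hil_p)|$ if and only if $X(\theta,1)$
has finite rank for all $\theta<1$.

We define two deformations of a path~$X$.  For $0\le s\le1/4$ and
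$1/2\le\lambda\le1$, let
\begin{align*}
  (D_sX)(\theta)&\defeq J\bigl(X(\theta,\theta+s)\bigr)
  &&\text{for $\theta\ge0$,}\\
  (C_\lambda X)(k+\theta)&\defeq X(k+\lambda\theta)
  &&\text{for $k\in\N$, $0\le\theta<1$.}
\end{align*}
The arrows of $D_sX$ are obtained by applying~$J$ to the squares
$\bigl(X(\theta,\theta'),X(\theta+s,\theta'+s)\bigr)$.  With the image of a
linear map in place of~$J$, this would be the smoothing of persistence
modules in~\cite{Chazal}.  If $\theta+s\le\theta'$, then
$$
(\theta,\theta+s)\le(\theta+s,\theta+s)\le(\theta',\theta')
\le(\theta',\theta'+s)
$$
in the product order.  Hence Lemma~\ref{lem:J}(1) shows that
\begin{equation}  \label{eq:factor}
  (D_sX)(\theta,\theta')\quad\text{factors through}\quad X(\theta+s,\theta').
\end{equation}
In particular, $D_sX$ is again a path.

\begin{lemma}  \label{lem:continuous}
  The maps $D_s$ and~$C_\lambda$ are continuous homotopies on
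  $|\Cy(\Hil_p)|$ with $D_0=C_1=\id$.  The maps~$C_\lambda$ preserve all
  subcomplexes.
\end{lemma}

\begin{proof}
  On each simplex, $C_\lambda$ replaces~$\tau_j$ by
  $\min\{\tau_j/\lambda,1\}$.  This proves the assertions
  about~$C_\lambda$.  Lemma~\ref{lem:J}(1) yields $D_0=\id$.

  It remains to check that $D_sX$ is continuous in
  $(\tau,s)\in\Delta^q\times[0,1/4]$ for a fixed $q$-cycle $(E_j)$.  Cut
  this prism into finitely many convex cells along the hyperplanes where
  $\tau_j-s-\tau_k\in\Z$ for some $j,k$.  On the interior of a cell, the
  numbers~$\tau_j$ and the fractional parts of $\tau_j-s$ for $0\le j\le q$
  are distinct affine functions in a fixed order, say
  $0=\rho_0<\dots<\rho_{2q+1}$.  Put $\rho_{2q+2}\defeq1$.  For each~$l$
  there are fixed indices $i\le k$ with
  $$
  \tau_i\le\rho_l\le\rho_{l+1}\le\tau_{i+1},
  \qquad
  \tau_k\le\rho_l+s\le\rho_{l+1}+s\le\tau_{k+1}.
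  $$
  These inequalities persist for the affine extensions of the
  functions~$\rho_l$ to the closed cell.  They imply that $D_sX$ has the
  value $J(E_i\to E_k)$ on $[\rho_l,\rho_{l+1})$.  So on the closed cell,
  $D_sX$ comes from a fixed $(2q+1)$-cycle and the point
  $\rho\in\Delta^{2q+1}$, which depends continuously on $(\tau,s)$.
\end{proof}

Let $Y_\delta$ be the set of paths for which $X(\theta,\theta+\delta)$ has
finite rank for all~$\theta$.  We write~$X''$ for the last component of a
path~$X$.

\begin{lemma}  \label{lem:step}
  Let $X\in Y_{1/4}$ and $Z\defeq D_{1/4}X$.
  \begin{enumerate}
  \item We have $D_sX\in Y_{1/2}$ for $0\le s\le1/4$, and $Z\in Y_{1/4}$.
  \item Let $\ell\ge1/4$.  If $X''(\theta,\theta+\ell)=0$ for all~$\theta$,
    then $Z''(\theta,\theta+\ell-1/4)=0$ for all~$\theta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The first part of~(1) follows from~\eqref{eq:factor}.  The second part is
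  Lemma~\ref{lem:J}(2) for $f=X(\theta,\theta+1/4)$ and
  $g=X(\theta+1/4,\theta+1/2)$.

  For~(2), let $f\defeq X''(\theta,\theta+1/4)$ and
  $g\defeq X''(\theta+\ell-1/4,\theta+\ell)$.  The arrow in question is an
  operator $w\colon I(f)\to I(g)$ with
  $b_gwa_f=X''(\theta,\theta+\ell)=0$.  Since~$a_f$ has dense range
  and~$b_g$ is injective, $w=0$.
\end{proof}

\begin{proposition}  \label{pro:contractible}
  For a unital $C^\ast$-algebra, $\Cy(\Proj_p)$ is weakly contractible for
  all~$p$.
\end{proposition}

\begin{proof}
  Let $L\subseteq|\Cy(\Proj_p)|$ be compact.  By
  Proposition~\ref{pro:Morita}, it suffices to contract~$L$ within
  $|\Cy^\fin(\Hil_p)|$.

  We have $L\subseteq Y_{1/4}$ because all morphisms in~$\Proj_p$ have
  finite rank.  Since~$L$ lies in a finite subcomplex, there is $m\in\N$
  with $X(\theta,\theta+m)=0$ for all $X\in L$ and all~$\theta$.  We run the
  homotopy~$(D_s)$ successively $4m$ times.  By Lemma~\ref{lem:step}, this
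  deforms~$L$ within~$Y_{1/2}$ into a compact subset of~$Y_{1/4}$ on which
  the identity maps of the last components vanish.  That is, this subset
  lies in $|\Cy(\Hil_{p-1})|$.  We repeat the procedure with the functor~$J$
  for $\Hil_{p-1}$, and so on.  Since $|\Cy(\Hil_0)|$ is a point, we obtain
  a homotopy $H\colon L\times[0,1]\to Y_{1/2}$ from the inclusion to a
  constant map.

  If $X\in Y_{1/2}$, then $(C_{1/2}X)(\theta,1)=X(\theta/2,1)$ has finite
  rank for $\theta<1$.  Hence $C_{1/2}\circ H$ is a null homotopy of
  $C_{1/2}|_L$ within $|\Cy^\fin(\Hil_p)|$.  The homotopy~$(C_\lambda)$
  connects $C_{1/2}|_L$ to the inclusion within $|\Cy(\Proj_p)|$.
\end{proof}

\section{Computation of the Nil groups}
\label{sec:Nil}

Propositions \ref{pro:criterion} and~\ref{pro:contractible} take care of the
positive degrees.  We reach degree~$0$ by a suspension argument.  Let~$M$ be
the ring of operators on $\ell^2(A)$ and let $e\in M$ be the projection onto
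the first coordinate.  Then $eMe=A$, and $F\defeq MeM$ is the ideal of
finite rank operators.  The automorphisms~$\alpha_k$ act on~$M$ and
fix~$e$.  The ideal~$F$ is not closed, so that $M/F$ is not a
$C^\ast$-algebra.  However, Lemma~\ref{lem:roots} allows us to use the
Aluthge transform there.

\begin{lemma}  \label{lem:suspension}
  We have $\NK_1(M/F)=0$.
\end{lemma}

\begin{proof}
  First we observe that
  \begin{equation}  \label{eq:cancel}
    \text{if $yz$ has finite rank, then so has $|y|^{1/2}z$.}
  \end{equation}
  Indeed, $|y|z$ has the same absolute value as~$yz$, so that it has finite
  rank by Lemma~\ref{lem:roots}.  Hence $z^\ast|y|z$ has finite rank, and we
  apply Lemma~\ref{lem:roots} once more.

  Let $R\defeq M/F$.  The group $\Kr_0(\Nil_0)$ is generated by the classes
  $\{x\}\defeq[R^n,x]-[R^n,0]$.  We lift~$x$ to a matrix over~$M$, which we
  view as an operator between powers of $\ell^2(A)$ and still denote by~$x$.
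  Then $x^{(m)}$ has finite rank for some~$m$.  We prove $\{x\}=0$ by
  induction on~$m$, the case $m=1$ being trivial.

  Let $m\ge2$.  Consider the matrices $a\defeq|x|^{1/2}$,
  $b\defeq x|x|^{-1/2}$ and $\tilde x\defeq\Phi(a)b$ over~$M$.  Let
  $w\defeq\Phi^{m-2}(x)\cdots\Phi(x)$, which is the identity for $m=2$.
  Then
  $$
  x^{(m)}=\Phi^{m-1}(x)\,wx,
  \qquad
  \tilde x^{(m-1)}=zb
  \qquad\text{with $z\defeq\Phi^{m-1}(a)\,w$.}
  $$
  By~\eqref{eq:cancel}, $zx$ has finite rank.  Applying~\eqref{eq:cancel} to
  $x^\ast z^\ast$, we find that $|x^\ast|^{1/2}z^\ast$ has finite rank.  This
  operator has the same absolute value as $(zb)^\ast$.  Thus
  $\tilde x^{(m-1)}$ has finite rank, and $\{\tilde x\}=0$ by induction.
  Over~$R$, the maps $x$ and~$\tilde x$ are the two faces of the nilpotent
  $1$-cycle $(a,b)$.  Hence $\{x\}=\{\tilde x\}$ by
  Lemma~\ref{lem:constant}.  The assertion now follows
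  from~\eqref{eq:Nil}.
\end{proof}

The next lemma is a standard piece of Morita theory.  We include its short
proof.

\begin{lemma}  \label{lem:corner}
  If~$e$ is an idempotent in a unital ring~$\Lambda$, then the map
  $\K_0(e\Lambda e)\to\K_0(\Lambda e\Lambda)$ is injective.
\end{lemma}

\begin{proof}
  Let $p$ and~$q$ be idempotent matrices over $e\Lambda e$ with the same
  class in $\K_0(\Lambda e\Lambda)$.  They are stably isomorphic over
  $\Lambda e\Lambda\oplus\Z$.  After multiplying by an invertible integer
  matrix, we may assume that the isomorphism is the identity modulo
  $\Lambda e\Lambda$.  Let $P$ and~$Q$ be the $\Lambda$-modules defined by
  $p$ and~$q$.  We get an isomorphism
  $u\colon P\oplus\Lambda^k\to Q\oplus\Lambda^k$ whose corner
  $\Lambda^k\to\Lambda^k$ is $1+yz$, where $z\colon\Lambda^k\to G$ and
  $y\colon G\to\Lambda^k$ for some $G=(e\Lambda)^m$.  On
  $\Lambda^k\oplus G$ we have
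  $$
  \begin{pmatrix}1&-y\\0&1\end{pmatrix}
  \begin{pmatrix}1+yz&0\\0&1\end{pmatrix}
  \begin{pmatrix}1&0\\z&1\end{pmatrix}
  =\begin{pmatrix}1&-y\\z&1\end{pmatrix}.
  $$
  So we can modify $u\oplus\id_G$ by automorphisms until its corner on
  $\Lambda^k$ is the identity.  Clearing the corresponding rows and columns
  leaves an isomorphism $P\oplus G\cong Q\oplus G$.  Multiplying these
  modules by~$e$ on the right, we get $[p]=[q]$ in $\K_0(e\Lambda e)$.
\end{proof}

If~$A$ has no unit, let $A^+=A\oplus\mathbb{F}$ be its unitalization over
the field of scalars~$\mathbb{F}$.  We then interpret $\K_n(A\tw)$ as the
kernel of the split surjection
$\K_n(A^+\tw)\to\K_n(\mathbb{F}\tw)$, and similarly for the other rings
built from~$A$.

\begin{theorem}  \label{the:main}
  Let~$A$ be a real or complex $C^\ast$-algebra and let
  $\alpha_1,\dots,\alpha_r$ be $\ast$-automorphisms of~$A$.  Then the map
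  $\K_n(A)\to\K_n(A\tw)$ is an isomorphism for all $n\ge0$.  In particular,
  $\K_n(A)\cong\K_n(A[t])$ for all $n\ge0$.
\end{theorem}

\begin{proof}
  We may assume~$A$ unital because the general case follows from the cases
  $A^+$ and~$\mathbb{F}$.  For $n\ge1$, combine Propositions
  \ref{pro:criterion} and~\ref{pro:contractible}.

  For $n=0$, let $\Lambda\defeq M\tw$.  Then $e\Lambda e=A\tw$ and
  $\Lambda e\Lambda=F\tw$.  Decompose~$\N$ into infinitely many infinite
  sets, and let $v_0,v_1,\dots$ be the corresponding isometries of
  $\ell^2(A)$.  They are fixed by the automorphisms~$\alpha_k$.  Hence
  $\rho(x)\defeq\sum v_ixv_i^\ast$ extends to an endomorphism of~$\Lambda$
  that fixes the variables.  With $v\defeq\sum v_{i+1}v_i^\ast$, we have
  $\rho(\lambda)=v_0\lambda v_0^\ast+v\rho(\lambda)v^\ast$ for all
  $\lambda\in\Lambda$.  Thus $\rho_\ast=\id+\rho_\ast$ on $\K_0(\Lambda)$,
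  so that $\K_0(\Lambda)=0$.

  Consequently, the boundary map $\K_1((M/F)\tw)\to\K_0(F\tw)$ is
  surjective.  By Lemma~\ref{lem:suspension} and the naturality of the
  boundary map, $\K_0(F)\to\K_0(F\tw)$ is surjective.  Equivalently, the
  augmentation is injective on $\K_0(F\tw)$.  By Lemma~\ref{lem:corner}, it
  is injective on $\K_0(A\tw)$ as well.  This means that $\NK_0(A)=0$.
\end{proof}

For unital~$A$, the case $n=0$ says that every finitely generated projective
$A[t]$-module is stably extended from~$A$.  We record two further
consequences.  The first one is an algebraic Pimsner--Voiculescu sequence
for the twisted Laurent polynomial ring $A_\alpha[t,t^{-1}]$.

\begin{proposition}  \label{pro:consequences}
  Let~$A$ be a $C^\ast$-algebra and let $n\ge0$.  For each
  $\ast$-automorphism~$\alpha$, there is an exact sequence
  $$
  \K_n(A)\xrightarrow{1-\alpha_\ast}\K_n(A)\to\K_n(A_\alpha[t,t^{-1}])
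  \to\K_{n-1}(A)\xrightarrow{1-\alpha_\ast}\K_{n-1}(A),
  $$
  and $\K_n(A[t,t^{-1}])\cong\K_n(A)\oplus\K_{n-1}(A)$.  Furthermore,
  $\K_n(A)\cong\K_n(A[t_1,\dots,t_d])$ for $d\le n+1$ commuting variables.
\end{proposition}

\begin{proof}
  For any unital ring~$R$, the non-connective $\K$-theory spectrum of
  $R_\alpha[t,t^{-1}]$ is the sum of the mapping torus of~$\alpha$ on the
  spectrum of~$R$ and of the two $\NK$-spectra for $\alpha$
  and~$\alpha^{-1}$ (see~\cite{Lueck-Steimle}).  For $R=A$, the latter two
  do not contribute in degrees $n\ge0$ by Theorem~\ref{the:main}.

  Davis deduces from the Farrell--Jones theorem for~$\Z^d$ that
  $\K_n(R)\cong\K_n(R[t_1,\dots,t_d])$ provided
  $\K_j(R)\cong\K_j(R[t])$ for $n-d<j\le n$ (see~\cite{Davis}).  For
  $d\le n+1$, Theorem~\ref{the:main} verifies this hypothesis.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

In~\cite{Meyer}, the bimodule section also bounds the homological dimension
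of $C^\infty(K)$ by~$2$.  This has a counterpart for every unital
$C^\ast$-algebra.  Lemma~\ref{lem:flat} for $p=1$ verifies the equational
criterion of flatness for closed submodules of~$A^m$
(compare~\cite{Wodzicki}).  Second syzygies of finitely presented modules
are of this form, so that the weak global dimension of~$A$ is at most~$2$.
These syzygies are usually not finitely generated, and the classical proof
by resolution and d\'evissage does not apply.  Our argument needs the
section itself, not just the bound on the dimension.

The suspension argument of Section~\ref{sec:Nil} cannot simply be repeated
to reach negative degrees.  A second Eilenberg swindle would force us to
divide out the infinite repetitions of finite rank operators.  Already for
$A=\C$, the ideal that they generate among the operators on $\ell^2(M)$
meets the corner~$M$ in the compact operators instead of~$F$.  Thus we would
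only learn about the stabilization of~$A$, whose $\K$-regularity is known.
We do not know whether $\K_{-1}(A[t])\cong\K_{-1}(A)$ for all
$C^\ast$-algebras.

\end{document}
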